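\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{The Fr\"ohlich polaron: Newtonian dynamics at strong coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the motion of a Fr\"ohlich polaron in a weak and slowly varying potential when the coupling constant $\alpha\to\infty$.

\noindent We prove that the position of the electron concentrates on the solution of
\[
m\,\ddot q(t)+\nabla V(q(t))=0,\qquad m=\frac{8\pi}{3}\int_{\R^3}U^4dx,
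\]
where $U$ is the Pekar minimizer. This is the law of motion proposed by Landau and Pekar in 1948. The result reaches $\alpha^{2/7}$ phonon periods, during which the polaron travels $\alpha^{1/7}$ times its own radius. For the classical Landau--Pekar equations we obtain Newton's law at every fixed $\alpha$, with a remainder which is small uniformly in $t\in\R$.
\end{abstract}

\tableofcontents

\section{Introduction}

In plain words, a \emph{polaron} is an electron which moves in a polar crystal and carries along the polarization that it produces.

Landau and Pekar \cite{LP48} argued that, for a large coupling constant $\alpha$, this compound object responds to an external force like a classical particle with a mass proportional to $\alpha^4$. Our purpose is to derive this law of motion from the Schr\"odinger equation.

Set $h=\alpha^{-2}$. On $L^2(\R^3)\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $L^2(\R^3)$, consider the Fr\"ohlich Hamiltonian in strong coupling units,
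\[
H_0=p^2+\N+\phi(G_x),\qquad G_x(k)=g(k)e^{-ik\cdot x},\qquad g(k)=\frac1{\sqrt2\,\pi|k|}.
\]
Here $p=-i\nabla_x$, $[a_k,a_l^*]=h\,\delta(k-l)$, $\N=\int a_k^*a_k\,dk$, $a(f)=\int\overline{f(k)}a_k\,dk$ and $\phi(f)=a(f)+a^*(f)$. For $z\in L^2(\R^3)$ we call $\Omega_z$ the normalized coherent state, so that $a_k\Omega_z=z(k)\Omega_z$. If $\|\psi\|_{L^2}=1$, the energy of $\psi\otimes\Omega_z$ is
\begin{equation}\label{cle}
\mathcal E(\psi,z)=\la\psi,(p^2+W_z)\psi\ra+\|z\|^2=J(\psi)+\|z+\sigma_\psi\|^2,
\end{equation}
where $W_z(x)=2\Re\la G_x,z\ra$, $\sigma_\psi=\int G_x|\psi(x)|^2dx$ and
\[
J(\psi)=\int|\nabla\psi|^2dx-\iint\frac{|\psi(x)|^2|\psi(y)|^2}{|x-y|}\,dx\,dy .
\]
Let $J_*$ be the minimum of $J$ on the unit sphere of $L^2$, and let $U$ be its positive radial minimizer \cite{Li77}. The polaron at rest at the point $y$ is described by
\[
U_y=U(\cdot-y),\qquad \varphi_y=-\sigma_{U_y}=e^{-ik\cdot y}\varphi_0 .
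\]

We give the polaron a small velocity $\eps v_0$, we add the potential $V_\eps(x)=\eps^2V(\eps x)$, and we measure time in units of $\eps^{-2}$ inverse phonon frequencies. This leads to the Cauchy problem
\begin{equation}\label{P}\tag{$P_\alpha$}
\left\{\begin{array}{ll}
ih\eps^2\partial_t\Psi=H\Psi,& H=H_0+V_\eps,\\[4pt]
\Psi(0)=\Psi_0=U_{q_0/\eps}\otimes\Omega_{z_0},\quad& z_0=(1+\eps v_0\cdot k)\,\varphi_{q_0/\eps},
\end{array}\right.
\end{equation}
with $q_0,v_0\in\R^3$ fixed. Our hypotheses are these:

\begin{description}
\item (i) $V:\R^3\to\R$ is of class $C^2$ and, for some $L$,
\begin{equation}\tag{$V_0$}\label{V0} V\ge0,\end{equation}
\begin{equation}\tag{$V_1$}\label{V1} |\nabla^2V|\le L;\end{equation}
\item (ii) $\alpha^{-1/7}\le\eps\le(\log\alpha)^{-1}$.
\end{description}

\begin{theorem}\label{main}
Assume (i) and (ii), and let $q(t)$ solve
\[
\left\{\begin{array}{l}m\,\ddot q+\nabla V(q)=0,\\ q(0)=q_0,\quad \dot q(0)=v_0,\end{array}\right.
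\qquad m=\frac{8\pi}3\int_{\R^3}U^4dx .
\]
There are $C$ and $\alpha_0$, depending only on $V,q_0,v_0$, such that for $\alpha\ge\alpha_0$ the solution of \eqref{P} satisfies
\[
\big\|\min\{|\eps x-q(t)|,1\}\,\Psi(t)\big\|\le C\eps^{1/4}e^{C|t|}\qquad\text{for all }t\in\R.
\]
\end{theorem}

The classical counterpart of \eqref{P} is the system of Landau--Pekar equations
\begin{equation}\label{LP}
ih\eps^2\partial_t\psi=(p^2+W_z+V_\eps)\psi,\qquad i\eps^2\partial_tz=z+\sigma_\psi .
\end{equation}
For this system no relation between $\eps$ and $\alpha$ is needed. Let $\Sigma$ be the form domain of $p^2+V_\eps$.

\begin{theorem}\label{mainLP}
Assume (i) and fix $E,\alpha_0>0$. There are $C,\eps_0>0$ with the following property. Let $\alpha\ge\alpha_0$ and $\eps\le\eps_0$, and let $(\psi,z)\in C(\R,\Sigma\times L^2)$ be a solution of \eqref{LP} such that, at all times,
\begin{equation}\label{low}
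\|\psi\|=1,\qquad \mathcal E(\psi,z)+\la\psi,V_\eps\psi\ra\le J_*+E\eps^2 .
\end{equation}
Then there are $q_\eps,p_\eps\in C^1(\R,\R^3)$ such that, for all $t\in\R$,
\begin{gather*}
\big\|\min\{|\eps x-q_\eps(t)|,1\}\,\psi(t)\big\|\le C\eps^{1/4},\\
\big|(m+\tfrac12h^2)\,\dot q_\eps(t)-p_\eps(t)\big|+\big|\dot p_\eps(t)+\nabla V(q_\eps(t))\big|\le C\eps^{1/4}.
\end{gather*}
For the data $\psi(0)=e^{ih\eps v_0\cdot x/2}U_{q_0/\eps}$, $z(0)=z_0$ we have $q_\eps(0)=q_0$ and $p_\eps(0)=(m+\frac12h^2)v_0+O(\eps)$.
\end{theorem}

Some comments on the hypotheses are in order.

\begin{rem}
The usual Fr\"ohlich Hamiltonian, with electron mass $1/2$ and phonon frequency $1$, is unitarily equivalent to $\alpha^2H_0$, lengths being magnified by the factor $\alpha$. In the usual units the masses in the two theorems are therefore $\alpha^4m$ and $\alpha^4m+\frac12$. Neither theorem involves an ultraviolet cutoff.
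\end{rem}

\begin{rem}
Assumption (i) allows both $V=0$ and the harmonic trap. The two quantities in \eqref{low} are the first integrals of \eqref{LP}, so \eqref{low} is in effect a condition on the initial data. For the Cauchy problem with $V=0$ see \cite{FG17}.
\end{rem}

\begin{rem}
The kinetic energy of the polaron, of order $\eps^2$, is much smaller than its binding energy, which is of order $1$. This is what keeps it in one piece. On the other hand, $\eps^2$ is much larger than the energy $h$ of one phonon, so conservation of energy does not forbid friction. We do not claim that the exponents $1/7$ and $1/4$ are optimal, and the range $\alpha^{-1}\ll\eps<\alpha^{-1/7}$ is not treated here. The upper bound in (ii) serves to remove an auxiliary wall at the end of the proof.
\end{rem}

To our knowledge, it had not been proved, either for \eqref{P} or for \eqref{LP}, that a polaron moves according to Newton's law with the Landau--Pekar mass. The earlier results are of three kinds.

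The first kind is static. The ground state energy satisfies
\begin{equation}\label{DV}
\inf\operatorname{spec}H_0\to J_*\qquad\text{as }\alpha\to\infty
\end{equation}
by \cite{DV83,LT97}. The Landau--Pekar mass has been identified in the energy--momentum relation below the one phonon threshold \cite{MMS23,BS24}, and in its curvature at zero momentum \cite{Br24}; see also \cite{BMSV}. For the system \eqref{LP} the closest work is that of Feliciangeli, Rademacher and Seiringer \cite{FRS22}. They point out that the travelling waves postulated in \cite{LP48} are not expected to exist, and they recover the mass by minimizing the energy at a given \emph{initial} velocity. This leaves open whether the velocity persists and how it responds to a force. Travelling waves do exist if the phonon dispersion is modified \cite{Ra24}.

The second kind derives \eqref{LP} from the quantum dynamics \cite{FG17,LRSS21,LMRSS21,FRS21}. These results approximate the whole wave function, which we do not attempt, but their time scale is the phonon period. On that scale our polaron moves by a vanishing fraction of its radius.

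The third kind concerns effective dynamics of dressed particles in other models, classical \cite{KKS99} or quantum \cite{TS02,BCFFS13}. These works start from a family of exact travelling waves or of dressed one particle states. No such family is available at the velocities considered here.

Our approach comes from the paper of Benci, Ghimenti and Micheletti \cite{BGM} on solitons of the nonlinear Schr\"odinger equation. They observe that, if the internal energy dominates the dynamical energy, then energy conservation and the minimality of the ground state keep the solution concentrated forever. Newton's law is then read off from the balance laws for the barycenter and the momentum, with no approximate solution. For the polaron both balance laws have to be replaced: there is no Galilean invariance relating velocity to momentum, and the energy does not control the momentum. We use a center which depends only on the polarization, and a momentum truncated at high frequency. The truncation follows the almost conservation laws of \cite{CKSTT}. We also borrow the commutator bound of \cite{LY58}, the reduction to finitely many oscillators of \cite{LT97,FS21}, and the coordinates near the manifold of minimizers used in \cite{FeS21}.

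\subsection{Notations}

Scalar products are linear in the second argument. For $A\subset\R^3$ we write $\N_A=\int_Aa_k^*a_k\,dk$. For a vector of operators, $\|\eta\Phi\|^2=\sum_j\|\eta_j\Phi\|^2$. The Heisenberg derivative is
\[
\dot B=\frac{i}{h\eps^2}[H,B].
\]
We fix a smooth $\zeta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and three scales
\[
\mu=\eps^{-1/6},\qquad\Lambda=\eps^{-3/4},\qquad R=\eps^{-2}.
\]
The number $\eps$ is always small, and constants are independent of $\eps$ and $h$. In all statements about the quantum problem from Section \ref{prel} on we assume $h\le\eps^{14}$, which is the lower bound in (ii).

\section{General features of the Fr\"ohlich model}

\subsection{The first integrals}

\textbf{Energy.} Let $A\subset\{|k|\ge K\}$. Then $1_AG_x=\operatorname{div}_xF_x$, where $F_x=ik|k|^{-2}1_AG_x$ has norm at most $CK^{-1/2}$. Integrating by parts we obtain the Lieb--Yamazaki bound
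\begin{equation}\label{LY}
|\la\Phi,\phi(1_AG_x)\Phi\ra|\le CK^{-1/2}\|p\Phi\|\,\|(\N_A+h)^{1/2}\Phi\|.
\end{equation}
Hence, for $h\le1$, $H_0$ is defined as a closed form and
\begin{equation}\label{apr}
p^2+\N\le2H_0+C .
\end{equation}
If $G_x$ is replaced by $G_x^\kappa=1_{|k|\le\kappa}G_x$, then \eqref{apr} holds uniformly in $\kappa$. By \eqref{LY} the corresponding operators converge to $H$ in the norm resolvent sense as $\kappa\to\infty$, and so their unitary groups converge strongly.

It is thus enough to prove Theorem \ref{main} with a cutoff $\kappa\ge R$ and with constants independent of $\kappa$. \emph{From now on $H_0$ and $H$ contain such a cutoff}; the classical objects $J,\mathcal E,W_z,\varphi_y$ do not. Then $H$ is selfadjoint on $D(p^2+V_\eps)\cap D(\N)$. By \eqref{DV}, \eqref{LY} and \eqref{apr},
\begin{equation}\label{DV2}
H_0\ge J_*-o(1)\qquad\text{as }\eps,h\to0 .
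\end{equation}

\medskip\noindent\textbf{Momentum.} The operator $hp+\int k\,a_k^*a_k\,dk$ commutes with $H_0$. We use its truncated and rescaled version
\[
P=\frac1\eps\Big(h\beta(p)+\int\beta(k)\,a_k^*a_k\,dk\Big),\qquad \beta(k)=k\,\zeta(|k|/\Lambda).
\]
The commutation relations give
\begin{equation}\label{Pdot}
\la\Psi,\dot P\Psi\ra=\frac i\eps\big\la\Psi,[V(\eps x),\beta(p)]\Psi\big\ra+\frac2{\eps^3}\Re\big(iS(\Psi)\big),
\end{equation}
where, $\hat\Psi$ being the Fourier transform in $x$,
\begin{gather*}
S(\Psi)=\iint_{|k|\le\kappa}g(k)\,s(p,k)\,\big\la\hat\Psi(p+k),a_k\hat\Psi(p)\big\ra_{\mathcal F}\,dp\,dk,\\
s(p,k)=\beta(p)+\beta(k)-\beta(p+k).
\end{gather*}
The operator $\beta(p)$ is a convolution with a kernel $\check\beta$ such that $\int|y|^2|\check\beta|\,dy\le C/\Lambda$. So Taylor's formula and \eqref{V1} yield, in operator norm,
\begin{equation}\label{Vcomm}
\frac i\eps[V(\eps x),\beta_j(p)]=-\nabla V(\eps x)\cdot(\nabla\beta_j)(p)+O(\eps/\Lambda).
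\end{equation}
Note also that \eqref{V0} and \eqref{V1} imply
\begin{equation}\label{gradV}
|\nabla V|^2\le2LV .
\end{equation}
Identity \eqref{Pdot} is first checked on finite particle vectors which are $C_c^\infty$ in $x$. It extends to $D(H)$, in the sense of forms, because both sides are continuous in the graph norm.

\subsection{The classical polaron}

We use two known facts. The minimizer $U$ is unique up to translations and phases \cite{Li77}, and it is a Schwartz function. Moreover, for $\|\psi\|=1$,
\[
J(\psi)-J_*\ge c\inf_{y,\vartheta}\|\psi-e^{i\vartheta}U_y\|_{H^1}^2 ;
\]
this is proved in \cite{FRS21} and rests on the nondegeneracy theorem of \cite{Le09}. By the Hardy--Littlewood--Sobolev and H\"older inequalities, $\|\sigma_\psi-\sigma_{U_y}\|\le C\|\psi-e^{i\vartheta}U_y\|_{L^3}$. So \eqref{cle} gives
\begin{equation}\label{coer}
\mathcal E(\psi,z)-J_*\ge c\inf_{y,\vartheta}\big(\|\psi-e^{i\vartheta}U_y\|_{H^1}^2+\|z-\varphi_y\|^2\big).
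\end{equation}
We shall often use that the tails of $U$, $\hat U$ and $\varphi_0$ beyond any of the scales $\mu,\Lambda,R$ are smaller than every power of $\eps$, also with polynomial weights.

We call $\xi\in L^2(\R^3)$ \emph{real} if $\xi(-k)=\overline{\xi(k)}$. Scalar products of real elements are real numbers, and every $z$ splits uniquely as $z=\xi+i\eta$ with $\xi,\eta$ real. We have $W_z=W_\xi$. The functions $G_x^\kappa$, $\sigma_\psi$, $\varphi_y$ and $\partial_j\varphi_y:=\partial_{y_j}\varphi_y=-ik_j\varphi_y$ are real. By Plancherel's theorem $\int|k|^2|\varphi_0|^2dk=4\pi\int U^4dx$, and therefore
\begin{equation}\label{mass}
\la\partial_i\varphi_y,\partial_j\varphi_y\ra=-\la\varphi_y,\partial_i\partial_j\varphi_y\ra=\frac m2\,\delta_{ij}.
\end{equation}

\subsection{A heuristic argument}

The following lines explain the plan. They are not part of the proof.

By \eqref{LP} the polarization $\xi$ obeys $\eps^2\dot\xi=\eta$, whatever the electron does. By \eqref{coer} it stays close to some $\varphi_y$. Projecting on the tangent space and using \eqref{mass} we find $m\eps^2\dot y\approx2\la\nabla\varphi_y,\eta\ra$. The right hand side is also the linear part of the field momentum $\la z,kz\ra$ at $z=\varphi_y$. If the quadratic part were negligible, the momentum would be $m$ times the velocity, and the balance of momentum would be Newton's law.

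The quadratic part need not be negligible, since short waves carry much momentum and little energy. It becomes negligible after a truncation at $|k|\sim\Lambda\ll\eps^{-1}$. The price is the friction term $S$ in \eqref{Pdot}. This term is small because in each of its interactions at least two of the three waves have high frequency.

\section{Preliminary results}\label{prel}

Until the proof of Theorem \ref{main} we allow $V$ to depend on $\eps$. Besides \eqref{V0} and \eqref{V1}, we assume that for some fixed $c_0>0$
\begin{equation}\tag{$V_2$}\label{V2}
V_\eps(x)\ge c_0\qquad\text{for }|x|\ge R/4 .
\end{equation}
The constants depend on $V$ only through $L$ and $c_0$.

\subsection{Definition and dynamics of the center}

For real $\xi$ let $d(\xi)=\inf_y\|\xi-\varphi_y\|$.

\begin{lemma}\label{tube}
There is $\delta>0$ such that, for $d(\xi)<3\delta$, the infimum is attained at a unique point $y(\xi)$. The map $y$ is smooth, its first two derivatives are bounded, and for real $\eta$
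\begin{equation}\label{Dy}
Dy(\xi)\eta=\frac2m\la\nabla\varphi_{y(\xi)},\eta\ra+O\big(d(\xi)\|\eta\|\big).
\end{equation}
\end{lemma}

\begin{proof}
The quantity $\|\varphi_y-\varphi_{y'}\|^2$ is a continuous function of $y-y'$. It is positive off the origin and tends to $2\|\varphi_0\|^2$ at infinity. With \eqref{mass} this gives
\begin{equation}\label{emb}
\|\varphi_y-\varphi_{y'}\|\ge c\min\{|y-y'|,1\}.
\end{equation}
So the points $y$ with $\|\xi-\varphi_y\|\le3\delta$ lie in a ball of radius $C\delta$. We have to maximize $y\mapsto\la\xi,\varphi_y\ra$, whose Hessian is $-\frac m2I+O(\|\xi-\varphi_y\|)$. For small $\delta$ this function is uniformly concave on the ball. The implicit function theorem, applied to $\la\xi,\nabla\varphi_y\ra=0$, gives the remaining statements.
\end{proof}

We define, with $d=d(\xi)$ and $y=y(\xi)$,
\[
Y(\xi)=\zeta\Big(\frac d\delta\Big)\zeta\Big(\frac{|y|}{2R}\Big)\,y,\qquad
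\chi(\xi)=1-\zeta\Big(\frac{2d}\delta\Big)\zeta\Big(\frac{|y|}R\Big),
\]
and we put $Y=0$, $\chi=1$ when $d\ge3\delta$. Then $Y=y$ on the open set $\{\chi<1\}$, and
\begin{equation}\label{Ybd}
|Y|\le4R,\qquad\|DY\|+\|D^2Y\|\le CR,\qquad\|D\chi\|\le C .
\end{equation}

To turn these functions into operators we select finitely many modes. Let $\X$ consist of the products of $1_{|k|\le R}\,g$ with the polynomials in $k$ of degree at most $\nu=\lceil100R^2\rceil$. Its dimension $n$ is at most $C\eps^{-12}$, so that
\begin{equation}\label{nh}
nh\le C\eps^2 .
\end{equation}
We write $f=f^\parallel+f^\perp$ with $f^\parallel\in\X$ and $f^\perp\perp\X$. For $|x|\le10R$, the Taylor expansion of $e^{-ik\cdot x}$ gives
\begin{equation}\label{app1}
\|(1_{|k|\le R}G_x)^\perp\|\le CR^{1/2}\frac{(10R^2)^{\nu+1}}{(\nu+1)!}\le C\eps .
\end{equation}
Since $\partial_j\varphi_y=\int G_x\,\partial_{x_j}(U_y^2)\,dx$, it follows from \eqref{app1} and from the decay of $U$ and $\varphi_0$ that
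\begin{equation}\label{app2}
\|(\partial_j\varphi_y)^\perp\|\le C\eps\qquad\text{for }|y|\le4R .
\end{equation}

The space $\X$ has an orthonormal basis $e_1,\dots,e_n$ of real elements. We identify $(\xi_j)\in\R^n$ with $\xi=\sum\xi_je_j$ and use the Schr\"odinger representation $\mathcal F=L^2(\R^n,d\xi)\otimes\mathcal F(\X^\perp)$, in which
\[
a(e_j)=\xi_j+i\eta_j,\qquad\eta_j=-\frac{ih}2\partial_{\xi_j},\qquad
\N=\|\xi\|^2+\eta^2-\frac{nh}2+\N_\perp .
\]
With $A_\xi=p^2+W_\xi(x)+\|\xi\|^2-J_*$ we obtain
\begin{equation}\label{split}
H-J_*=\eta^2+A_\xi+V_\eps+\N_\perp+\phi\big((G_x^\kappa)^\perp\big)-\frac{nh}2 .
\end{equation}
The \emph{center} of the polaron is the multiplication operator
\[
X=\eps Y(\xi).
\]
If $w(\xi)$ is bounded together with its first two derivatives, it preserves $D(H)$ and commutes with all the terms of \eqref{split} except $\eta^2$. Hence
\begin{equation}\label{comm}
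[H,w]=-ih\nabla_\xi w\cdot\eta-\frac{h^2}4\Delta_\xi w .
\end{equation}
In particular
\begin{equation}\label{Xdot}
\la\Psi,\dot X\Psi\ra=\frac1\eps\Re\sum_{j=1}^n\la(\partial_{\xi_j}Y)\Psi,\eta_j\Psi\ra .
\end{equation}

\subsection{Concentration results}

We call \emph{forbidden region} the set
\[
\mathcal B=\{(x,\xi):\ \chi(\xi)\ne0\ \text{ or }\ |x-Y(\xi)|>\mu\}.
\]

\begin{lemma}\label{fiber}
For every real $\xi$ we have $A_\xi\ge0$ and $p^2\le C(1+A_\xi)$. Moreover, on functions supported in $\{|x|\le R/2\}$,
\[
\|\xi-\varphi_{Y(\xi)}\|^2+p^21_{|p|>\mu}+1_{\mathcal B}\le C(A_\xi+\eps^2).
\]
\end{lemma}

\begin{proof}
Let $\|\psi\|=1$ and $r^2=\la\psi,A_\xi\psi\ra=\mathcal E(\psi,\xi)-J_*\ge0$. By \eqref{coer} there are $y',\vartheta$ with
\[
\|\psi-e^{i\vartheta}U_{y'}\|_{H^1}+\|\xi-\varphi_{y'}\|\le Cr .
\]
This gives the bound on $p^2$. It also shows that the expectation of the left hand side of the last claim is at most $C(1+r^2)$, which is enough when $r\ge r_0$, for any fixed $r_0>0$.

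If $r<r_0$ with $r_0$ small, then $d(\xi)<\delta/2$. The support condition forces $|y'|\le R/2+C$, and \eqref{emb} gives $|y(\xi)-y'|\le Cr$. Hence $\chi(\xi)=0$, $Y(\xi)=y(\xi)$, and we may replace $y'$ by $Y(\xi)$. The claim now follows from the smallness of the tails of $U$ and $\hat U$.
\end{proof}

The distance of a quantum state from a polaron at rest is measured by
\[
\mathcal D(\Phi)=\big\la\Phi,\big(\eta^2+\N_\perp+\|\xi-\varphi_Y\|^2+p^21_{|p|>\mu}+1_{\mathcal B}+V_\eps\big)\Phi\big\ra .
\]

\begin{theorem}\label{conc}
There is $C_0\geq1$ such that $T:=\eps^{-2}(H-J_*)+C_0\ge1$. With $\|\Phi\|_T=\|T^{1/2}\Phi\|$ we have
\[
\mathcal D(\Phi)\le C\eps^2\|\Phi\|_T^2,\qquad\la\Phi,(p^2+\N)\Phi\ra\le C\|\Phi\|_T^2 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\Phi$ be supported in $\{|x|\le R/2\}$. We have
\[
(G^\kappa_x)^\perp=(1_{|k|\le R}G_x)^\perp+1_{R<|k|\le\kappa}G_x,\qquad \N_{\{|k|>R\}}\le\N_\perp .
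\]
By \eqref{app1}, \eqref{LY} and Lemma \ref{fiber}, on such vectors
\[
-\phi\big((G_x^\kappa)^\perp\big)\le\tfrac12\N_\perp+C\eps^2(1+p^2)\le\tfrac12\N_\perp+\tfrac12A_\xi+C\eps^2 .
\]
Then \eqref{split}, \eqref{nh} and Lemma \ref{fiber} give $c\,\mathcal D(\Phi)\le\la\Phi,(H-J_*+C\eps^2)\Phi\ra$.

\emph{Step 2.} Put $\mathcal Q(\Phi)=\la\Phi,(1+p^2+\N+V_\eps)\Phi\ra$, and note that $\mathcal D\le C\mathcal Q$. On vectors supported in $\{|x|\ge R/4\}$ we have $H-J_*\ge V_\eps/2\ge c_0/2$, by \eqref{DV2} and \eqref{V2}. Together with \eqref{apr} this gives $c\,\mathcal Q(\Phi)\le\la\Phi,(H-J_*)\Phi\ra$ for these vectors.

\emph{Step 3.} Take smooth functions $j_1,j_2\ge0$ of $x$, supported in the two regions above, with $j_1^2+j_2^2=1$ and $|\nabla j_i|\le C/R$. The IMS localization formula gives, for general $\Phi$,
\[
c\,\mathcal D(j_1\Phi)+c\,\mathcal Q(j_2\Phi)\le\la\Phi,(H-J_*+C\eps^2)\Phi\ra .
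\]
Now $\Phi=j_1\Phi+\frac{j_2}{1+j_1}\,j_2\Phi$, and $\frac{j_2}{1+j_1}$ is bounded with bounded gradient. Hence $\mathcal D(\Phi)\le2\mathcal D(j_1\Phi)+C\mathcal Q(j_2\Phi)$. This proves $T\ge1$, for $C_0$ large, and the first inequality. The second one follows from \eqref{apr}.
\end{proof}

\begin{cor}\label{fluct}
Let $b_k=a_k-\varphi_Y(k)$. Then
\begin{equation}\label{b}
\int\|b_k\Phi\|^2dk+\la\Phi,\N_{\{|k|>\mu\}}\Phi\ra\le C\eps^2\|\Phi\|_T^2,
\end{equation}
\begin{equation}\label{Pbd}
|\la\Phi',P\Phi\ra|\le C\|\Phi'\|_T\|\Phi\|_T .
\end{equation}
\end{cor}

\begin{proof}
As a function of $k$, $b_k\Phi$ is the sum of $(\xi-\varphi_Y)(k)\Phi$, of $i\sum_je_j(k)\eta_j\Phi$, and of a part whose squared norm is $\la\Phi,\N_\perp\Phi\ra$. So $\int\|b_k\Phi\|^2dk\le3\mathcal D(\Phi)$. Since $|\varphi_Y(k)|=|\varphi_0(k)|$ has a negligible tail, \eqref{b} follows.

Next we insert $a_k=\varphi_Y(k)+b_k$ in $\int\beta(k)\la a_k\Phi',a_k\Phi\ra dk$. The term without $b_k$ vanishes, because $\beta$ is odd. The other terms are bounded by $C(\eps+\Lambda\eps^2)\|\Phi'\|_T\|\Phi\|_T$, because $\|\beta\varphi_0\|\le C$ and $|\beta|\le2\Lambda$. Finally $\|h\beta(p)\|\le2h\Lambda\le\eps$.
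\end{proof}

Let $\Pi_E$ be the spectral projection of $T$ on $[1,E]$. Its range is invariant under the flow. From now on the constants, and the required smallness of $\eps$, may depend on $E$. On this range we can also bound products of two fluctuations.

\begin{lemma}\label{second}
Let $\Psi=\Pi_E\Psi$, $\|\Psi\|=1$, and $F(p)=|p|\hat\Psi(p)$. Then
\begin{gather*}
\int\|F\|^2dp\le C,\qquad\int_{|p|>\mu}\|F\|^2dp\le C\eps^2,\\
\iint_{|p|>\mu\text{ or }|k|>\mu}\|a_kF(p)\|^2dp\,dk\le C\eps^2,\qquad
\iint_{|p|,|k|>\mu}\|a_kF(p)\|^2dp\,dk\le C\eps^4 .
\end{gather*}
\end{lemma}

\begin{proof}
The first line is contained in Theorem \ref{conc}. Both $\Psi$ and $H\Psi$ belong to $D(\N)$, so $(p^2+V_\eps+\N)\Psi=H\Psi-\phi(G_x^\kappa)\Psi\in D(\N^{1/2})$. We may therefore use the identity
\[
Ha_k\Psi=a_kH\Psi-ha_k\Psi-hG^\kappa_x(k)\Psi .
\]
Together with \eqref{LY} it gives
\begin{align*}
\int_A\|a_k\Psi\|_T^2dk&=\Re\la\N_A\Psi,T\Psi\ra-\frac h{\eps^2}\big\la\Psi,\big(\N_A+\tfrac12\phi(1_AG^\kappa_x)\big)\Psi\big\ra\\
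&\le E\,\|\N_A^{1/2}\Pi_E\|^2+Ch\eps^{-2},
\end{align*}
where we used that $T\Psi$ lies in the range of $\Pi_E$. The right hand side is at most $C$ for $A=\R^3$, and at most $C\eps^2$ for $A=\{|k|>\mu\}$ by \eqref{b}. We conclude by applying Theorem \ref{conc} to $\Phi=a_k\Psi$ and integrating in $k$.
\end{proof}

\section{The final result}

\subsection{The electron and the center}

We first show that at low energy the electron is bound to the center.

\begin{lemma}\label{bound}
There is $a>0$ such that
\begin{equation}\label{agm}
\|\chi\Pi_E\|+\|\chi\eta\Pi_E\|\le Ch,\qquad\|e^{a(|x-Y|-\mu)_+}\Pi_E\|\le C .
\end{equation}
In particular
\begin{equation}\label{xX}
\|(\eps x-X)\Pi_E\|\le C\eps\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $w(x,\xi)$ be real valued, bounded, Lipschitz and zero outside $\mathcal B$. Put $\Gamma=(|\nabla_xw|^2+\frac{h^2}4|\nabla_\xi w|^2)^{1/2}$. For a unit vector $\Psi=\Pi_E\Psi$, Theorem \ref{conc} and the IMS formula for \eqref{split} give
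\begin{align*}
\|w\Psi\|^2+\|\eta w\Psi\|^2\le C\eps^2\|w\Psi\|_T^2&=C\eps^2\Re\la w\Psi,wT\Psi\ra+C\|\Gamma\Psi\|^2\\
&\le CE\eps^2\|w\Pi_E\|^2+C\|\Gamma\Pi_E\|^2 .
\end{align*}
We take the supremum over $\Psi$ and absorb the first term on the right. This gives
\[
\|w\Pi_E\|+\|\eta w\Pi_E\|\le C\|\Gamma\Pi_E\| .
\]
The choice $w=\chi$ proves the first inequality, since $\|[\eta,\chi]\|\le Ch$.

Now take $w=\exp\big(a\min\{(|x-Y|-\mu)_+,M\}\big)-1$. By \eqref{Ybd} we have $\Gamma\le2a(w+1)$. So $\|w\Pi_E\|\le1$ if $a$ is small, and we let $M\to\infty$.
\end{proof}

\begin{lemma}\label{fT}
For every $f\in C_c^\infty(\R)$ we have $\|[X,f(T)]\Pi_E\|\le C_f\,\eps$.
\end{lemma}

\begin{proof}
By \eqref{comm}, \eqref{Ybd} and Theorem \ref{conc},
\[
\|[T,X]\Pi_E\|\le C\eps^{-1}(hR\eps+h^2nR)\le C\eps .
\]
Since $\Pi_E$ commutes with $T$, Duhamel's formula gives $\|[X,e^{isT}]\Pi_E\|\le C\eps|s|$. It remains to integrate against $\hat f(s)$.
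\end{proof}

\subsection{Equation of the travelling polaron}

The next theorem is Newton's law as an operator estimate. Its statement is invariant under the flow, so it holds with the same error at all times.

\begin{theorem}\label{newton}
Assume \eqref{V0}, \eqref{V1}, \eqref{V2} and $h\le\eps^{14}$. For every $E$ and for small $\eps$,
\[
\big\|\Pi_E(m\dot X-P)\Pi_E\big\|+\big\|\Pi_E\big(\dot P+\nabla V(\eps x)\big)\Pi_E\big\|\le C\eps^{1/4}.
\]
\end{theorem}

\begin{proof}
All the components of the two operators are symmetric. So it is enough to estimate their expectations in a unit vector $\Psi=\Pi_E\Psi$.

\emph{Step 1. The velocity.} Fix a component $l$. Put $c_j(\xi)=\la e_j,\partial_l\varphi_Y\ra\in\R$ and
\[
I=2\Re\sum_j\la c_j\Psi,\eta_j\Psi\ra .
\]
By \eqref{Dy} on $\{\chi<1\}$, and by \eqref{Ybd} elsewhere,
\[
\Big(\sum_j|m\,\partial_{\xi_j}Y_l-2c_j|^2\Big)^{1/2}\le C\|\xi-\varphi_Y\|+CR\chi .
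\]
Hence \eqref{Xdot}, Theorem \ref{conc} and \eqref{agm} give
\[
\eps m\la\Psi,\dot X_l\Psi\ra=I+O\big((\eps+Rh)\eps\big)=I+O(\eps^2).
\]
Expanding $P$ as in the proof of Corollary \ref{fluct}, we find
\[
\eps\la\Psi,P_l\Psi\ra=2\Re\int\la\beta_l(k)\varphi_Y(k)\Psi,b_k\Psi\ra\,dk+O(\Lambda\eps^2).
\]
By \eqref{app2} and $k_l\varphi_y=i\partial_l\varphi_y$, we have $\beta_l\varphi_Y=i\sum_jc_je_j+O(\eps)$ in $L^2(dk)$, uniformly in $\xi$. So, up to $O(\eps^2)$, the main term equals
\[
2\Re\sum_j\big\la ic_j\Psi,\big(\xi_j-\la e_j,\varphi_Y\ra+i\eta_j\big)\Psi\big\ra=I,
\]
because $c_j$ and $\xi_j-\la e_j,\varphi_Y\ra$ are real valued functions of $\xi$. We conclude that
\[
|\la\Psi,(m\dot X-P)\Psi\ra|\le C\Lambda\eps=C\eps^{1/4}.
\]

\emph{Step 2. The external force.} By \eqref{gradV} and Theorem \ref{conc} we have $\|\nabla V(\eps x)\Psi\|\le C$ and $\|1_{|p|>\Lambda}\Psi\|\le C\eps$. The matrix $\nabla\beta$ is bounded, and it is the identity for $|p|\le\Lambda$. By \eqref{Vcomm}, the first term on the right of \eqref{Pdot} is therefore $-\la\Psi,\nabla V(\eps x)\Psi\ra+O(\eps)$.

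\emph{Step 3. The friction.} It remains to prove that $|S(\Psi)|\le C\eps^{3+1/4}$. We fix one component and write, with $F$ as in Lemma \ref{second},
\[
S(\Psi)=\iint c(p,k)\la F(p+k),a_kF(p)\ra\,dp\,dk,\qquad c=\frac{1_{|k|\le\kappa}\,g(k)s(p,k)}{|p|\,|p+k|}.
\]
Let $n_1\le n_2\le n_3$ be the numbers $|p|,|k|,|p+k|$ in increasing order. Then $n_2\ge n_3/2$. Since $\beta$ is odd and uniformly Lipschitz, $|s|\le Cn_1$. Moreover $s=0$ if $n_3\le\Lambda$. Hence $n_2>\mu$ wherever $c\ne0$, and
\begin{equation}\label{c}
|c(p,k)|\le C(\Lambda+|k|)^{-2}.
\end{equation}
We distinguish four regions. In the first three we use the Cauchy--Schwarz inequality with the factors $|c|\,\|F(p+k)\|$ and $\|a_kF(p)\|$. In the first factor we integrate in $k$ with $p+k$ fixed.

(a) $n_1>\mu$. By \eqref{c}, $\int c^2dk\le C/\Lambda$. By Lemma \ref{second} this region contributes at most $C\Lambda^{-1/2}\,\eps\cdot\eps^2$.

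(b) $|k|\le\mu$, and (c) $|p|\le\mu$. In both cases $k$ ranges in a ball of radius $\mu$, so $\int c^2dk\le C\Lambda^{-4}\mu^3$. The two remaining frequencies exceed $\mu$. So each region contributes at most $C\Lambda^{-2}\mu^{3/2}\,\eps\cdot\eps$.

(d) $|p+k|\le\mu$. Here we move $a_k$ to the other side. The contribution is $\int_{|p|>\mu}\la Z(p),F(p)\ra dp$, where
\[
Z(p)=\int_{B_p}c(p,k)\,a_k^*F(p+k)\,dk,\qquad B_p=\{k:\ |p+k|\le\mu<|k|\}.
\]
By the commutation relations,
\begin{align*}
\|Z(p)\|^2={}&h\int_{B_p}c(p,k)^2\|F(p+k)\|^2dk\\
&+\iint_{B_p\times B_p}c(p,k)c(p,k')\la a_{k'}F(p+k),a_kF(p+k')\ra\,dk\,dk'.
\end{align*}
The integral in $p$ of the first term is at most $Ch$. The second term is at most $C\Lambda^{-4}\iint_{B_p\times B_p}\|a_{k'}F(p+k)\|^2dk\,dk'$. When $k'$ and $p+k$ are fixed, $p$ ranges in a ball of radius $\mu$. Since $|k'|>\mu$, Lemma \ref{second} gives
\[
\int\|Z(p)\|^2dp\le C(h+\Lambda^{-4}\mu^3\eps^2).
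\]
So this region contributes at most $C\eps(h^{1/2}+\Lambda^{-2}\mu^{3/2}\eps)$.

Adding the four bounds we obtain $|S(\Psi)|\le C\eps^3(\eps^{3/8}+\eps^{1/4}+\eps^5)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $|t|\le\log(1/\eps)$, since otherwise the estimate is trivial. Fix a smooth $\omega:\R^3\to[0,1]$ which vanishes for $|x|\le1/8$ and equals $1$ for $|x|\ge1/4$. Put
\[
\tilde V(q)=V(q)+\eps^{-2}\omega(\eps q),\qquad\tilde H=H_0+\tilde V_\eps=H+\omega(x/R).
\]
The potential $\tilde V$ satisfies \eqref{V0}, \eqref{V1} and \eqref{V2} uniformly in $\eps$. Since $V\ge0$, the velocity $\dot q$ is bounded, and so $\tilde V=V$ near $q(t)$ for the times considered. In this proof $T$ and $\Pi_E$ refer to $\tilde H$.

\emph{Step 1. The initial datum.} Let $y_0=q_0/\eps$, and let $D$ be the Weyl operator with $D^*a_kD=a_k+z_0(k)$ and $D\Omega_0=\Omega_{z_0}$. We have $z_0=\varphi_{y_0}+i\eps v_0\cdot\nabla\varphi_{y_0}$. Hence $W_{z_0}=W_{\varphi_{y_0}}$ and $\|z_0\|^2=\|\varphi_0\|^2+\frac m2\eps^2|v_0|^2$. The Euler--Lagrange equation of $U$ reads
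\[
(p^2+W_{\varphi_{y_0}}+\|\varphi_0\|^2)U_{y_0}=J_*U_{y_0}.
\]
Moreover $\|(\tilde V(\eps x)-V(q_0))U_{y_0}\|\le C\eps$, and the cutoff $\kappa$ changes $W_{z_0}$ by $O(\eps^3)$ in $L^\infty$. So, with $T_0=C_0+\frac m2|v_0|^2+V(q_0)$,
\[
(T-T_0)\Psi_0=\eps^{-2}D\,a^*(z_0+G_x^\kappa)\,U_{y_0}\otimes\Omega_0+O(\eps).
\]
We pair this identity with a vector $\Phi$ and integrate by parts in the region $|k|\ge1$, as in \eqref{LY}. Since $\|a^*(f)\Omega_0\|=h^{1/2}\|f\|$, we get
\[
|\la\Phi,(T-T_0)\Psi_0\ra|\le C(\eps+\eps^{-2}h^{1/2})(\|\Phi\|+\|p\Phi\|)\le C\eps\|\Phi\|_T .
\]
Take $E=2T_0$ and $\Phi=(1-\Pi_E)\Psi_0$. The left hand side is then at least $\frac12\|\Phi\|_T^2$, so that
\begin{equation}\label{tail}
\|(1-\Pi_E)\Psi_0\|_T\le C\eps .
\end{equation}
By \eqref{mass} and the oddness of $\beta$ we have $\la z_0,\beta z_0\ra=\eps mv_0+O(\eps^2)$. The variance of $\int\beta\,a_k^*a_k\,dk$ in $\Omega_{z_0}$ is $h\|\beta z_0\|^2$. Therefore
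\begin{equation}\label{init}
\|(\eps x-q_0)\Psi_0\|+\|(P-mv_0)\Psi_0\|\le C\eps .
\end{equation}

\emph{Step 2. The motion inside the wall.} For $i=1,2$ choose $f_i\in C_c^\infty((0,E+i))$ with $0\le f_i\le1$ and $f_i=1$ on $[1,E+i-1]$. Put
\[
\Pi=\Pi_{E+2},\qquad\mathcal U(t)=e^{-it\tilde H/(h\eps^2)},\qquad\tilde\Psi(t)=\mathcal U(t)f_1(T)\Psi_0 .
\]
By \eqref{tail}, $\|\Psi_0-\tilde\Psi(0)\|_T\le C\eps$. Consider the vectors
\[
u(t)=\mathcal U(t)^*\Pi\,(X-q(t))\tilde\Psi(t),\qquad w(t)=\mathcal U(t)^*\Pi\,(P-m\dot q(t))\tilde\Psi(t).
\]
They are $C^1$ in $t$, because $\Pi\tilde H$, $\Pi X\Pi$ and $\Pi P\Pi$ are bounded. We have $(1-\Pi)X\tilde\Psi=(1-\Pi)[X,f_2(T)]\tilde\Psi$. So Lemma \ref{fT} and \eqref{xX} give
\begin{equation}\label{close}
\|(\eps x-q(t))\tilde\Psi(t)\|\le\|u(t)\|+C\eps\mu .
\end{equation}
Theorem \ref{newton}, the equation of $q$, \eqref{V1} and \eqref{close} now yield
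\begin{align*}
\|\dot u\|&\le m^{-1}\|w\|+C\eps^{1/4},\\
\|\dot w\|&\le\|(\nabla\tilde V(\eps x)-\nabla\tilde V(q))\tilde\Psi\|+C\eps^{1/4}\le C\|u\|+C\eps^{1/4}.
\end{align*}
At time zero,
\begin{align*}
u(0)&=\Pi[X,f_1(T)]\Psi_0+f_1(T)(X-\eps x)\Psi_0+f_1(T)(\eps x-q_0)\Psi_0,\\
w(0)&=\Pi(P-mv_0)\Psi_0-\Pi(P-mv_0)(\Psi_0-\tilde\Psi(0)).
\end{align*}
Taking adjoints in Lemma \ref{fT} and in \eqref{xX}, and using \eqref{init}, we find $\|u(0)\|\le C\eps\mu$. By \eqref{init} and \eqref{Pbd}, $\|w(0)\|\le C\eps$. Gronwall's lemma and \eqref{close} give
\begin{equation}\label{inside}
\|(\eps x-q(t))\tilde\Psi(t)\|\le C\eps^{1/4}e^{C|t|}.
\end{equation}

\emph{Step 3. Removal of the wall.} Let $\theta(\xi)=\zeta(d/\delta)\,\zeta(32|y|/R)$, extended by zero for $d\ge3\delta$. Its first factor equals $1$ on $\{\chi<1\}$, so $\|D\theta\|+\|D^2\theta\|\le C(R^{-1}+\chi)$. By \eqref{comm}, \eqref{agm} and \eqref{nh},
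\[
\|[\tilde H,\theta]\tilde\Psi\|\le Ch(R^{-1}\eps+h)+Ch^2n(R^{-1}+h)\le Ch\eps^3 .
\]
On the support of $\omega(x/R)\theta(\xi)$ we have $|x-Y|\ge R/16$. The upper bound in (ii) means that $h\ge e^{-2/\eps}$. So \eqref{agm} gives
\[
\|\omega(x/R)\,\theta\tilde\Psi\|\le Ce^{-c/\eps^2}\le Ch\eps^3 .
\]
Since $(ih\eps^2\partial_t-H)\theta\tilde\Psi=\omega(x/R)\theta\tilde\Psi-[\tilde H,\theta]\tilde\Psi$, Duhamel's formula yields
\[
\|\Psi(t)-\theta\tilde\Psi(t)\|\le\|\Psi_0-\theta\tilde\Psi(0)\|+C\eps|t| .
\]
Finally $0\le1-\theta\le\chi+32\eps|X|$, and $\|X\tilde\Psi(0)\|\le C$ by \eqref{inside} and \eqref{xX}. So the first term on the right is $O(\eps)$. Together with \eqref{inside} this proves the estimate, with constants independent of $\kappa$. We let $\kappa\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainLP}]
Here $h\le\alpha_0^{-2}$ is arbitrary. We write $z=\xi+i\eta$ with $\xi,\eta$ real. By \eqref{low}, \eqref{coer} and \eqref{emb}, the point $y=y(\xi(t))$ is defined for all $t$ and, for a suitable phase,
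\begin{equation}\label{clconc}
\|\psi-e^{i\vartheta}U_y\|_{H^1}+\|z-\varphi_y\|\le C\eps,\qquad\int V(\eps x)|\psi|^2dx\le E .
\end{equation}
With $\gamma(x)=x\,\zeta(|x|/\mu)$ we set
\begin{gather*}
\bar x=y+\int\gamma(x-y)|\psi|^2dx,\qquad q_\eps=\eps\,\frac{my+\frac12h^2\bar x}{m+\frac12h^2},\\
p_\eps=\frac1\eps\big(h\la\psi,\beta(p)\psi\ra+\la z,\beta z\ra\big).
\end{gather*}
These functions are $C^1$, because $z\in C^1(\R,L^2)$ and $\psi\in C(\R,\Sigma)\cap C^1(\R,\Sigma^*)$. We have $|q_\eps-\eps y|\le C\eps\mu$, so \eqref{clconc} gives the first estimate of the theorem. The values at $t=0$ for the special data follow from \eqref{mass} and the oddness of $\gamma$ and $\beta$.

Since $\sigma_\psi$ is real, $\eps^2\dot\xi=\eta$. By \eqref{Dy} and \eqref{clconc}, and expanding $\la z,\beta z\ra$ around $\varphi_y$,
\[
m\eps\dot y=\frac2\eps\la\nabla\varphi_y,\eta\ra+O(\eps)=\frac1\eps\la z,\beta z\ra+O(\Lambda\eps).
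\]
In particular $|\eps\dot y|\le C$. The continuity equation $h\eps^2\partial_t|\psi|^2+2\operatorname{div}\Im(\bar\psi\nabla\psi)=0$ gives
\begin{align*}
\frac{h^2}2\eps\dot{\bar x}&=\frac h\eps\int D\gamma(x-y)\,\Im(\bar\psi\nabla\psi)\,dx+\frac{h^2}2\Big(\int(I-D\gamma(x-y))|\psi|^2dx\Big)\eps\dot y\\
&=\frac h\eps\la\psi,\beta(p)\psi\ra+O(\eps).
\end{align*}
Here we used that, by \eqref{clconc}, the $H^1$ norm of $\psi$ in each of the regions $|x-y|>\mu$ and $|p|>\mu$ is $O(\eps)$. Adding the two formulas we obtain $(m+\frac12h^2)\dot q_\eps=p_\eps+O(\eps^{1/4})$.

By \eqref{LP}, $\dot p_\eps$ equals the right hand side of \eqref{Pdot} with $\Psi=\psi$, with $z(k)$ in place of $a_k$, and with $\kappa=\infty$. After this replacement the bounds of Lemma \ref{second} follow at once from \eqref{clconc}. So Step 2 and the cases (a), (b), (c) in the proof of Theorem \ref{newton} apply unchanged. The integrand of $S$ is now bounded by $|c|\,|F(p+k)|\,|z(k)|\,|F(p)|$, so case (d) reduces to case (c) by exchanging $p$ and $p+k$. Hence
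\[
\dot p_\eps=-\int\nabla V(\eps x)|\psi|^2dx+O(\eps^{1/4}).
\]
By \eqref{clconc} we have $V(\eps x)\le2E$ at some point of the ball $|x-y|\le\mu$. So $|\nabla V(q_\eps)|\le C$, by \eqref{gradV} and \eqref{V1}. Splitting the integral at $|x-y|=\mu$, and using \eqref{gradV} and the Cauchy--Schwarz inequality in the outer part, we get
\[
\int|\nabla V(\eps x)-\nabla V(q_\eps)|\,|\psi|^2dx\le C\eps\mu+C\eps .
\]
Thus $\dot p_\eps=-\nabla V(q_\eps)+O(\eps^{1/4})$, uniformly in $t\in\R$.
\end{proof}

\end{document}
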